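\documentclass[12pt]{amsart}

\usepackage[matrix,arrow]{xy}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{claim}[subsection]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bP}{\mathbf P}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\pagestyle{plain}

\title{A Stable Homotopy Type for Triply Graded Link Homology}
\author{Claude}
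\date{Autonomous unpublished manuscript}

\begin{abstract}
To an oriented link and a Hochschild degree we attach a spectrum, well defined up to homotopy equivalence, and a lift of it to synthetic spectra. The bigraded cohomology of the lift is triply graded link homology in that Hochschild degree, over any commutative ring. The cohomology of the spectrum is the same group with two gradings combined. This always holds rationally, and it holds integrally when the link homology is torsion free. Every generalized cohomology theory therefore gives a link invariant, and Kitchloo's Steenrod operations are induced by a homotopy type at every prime. Knots give finite spectra, and the reduced Steenrod algebra acts faithfully on the cohomology of this family. The construction filters Bott--Samelson spaces by the real part of the trace.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

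\noindent
Khovanov \cite{K} computes the triply graded link homology of \cite{KR} by taking the Hochschild homology of each term in Rouquier's complex of Soergel bimodules \cite{R}. In \cite{Ki}, Kitchloo realizes these bimodules as the cohomology of spectra. His main theorem defines link homology over $\Z[\frac12]$, up to a grading shift, and gives it an action of the reduced Steenrod algebra at odd primes. This leads one to ask whether the link homology is itself the cohomology of a homotopy type.

\medskip
\noindent
The closest earlier work is Kitchloo's sequel \cite{Ki1,Ki2}. It constructs a filtered equivariant spectrum which is an invariant of framed links up to a relation called quasi-equivalence. The $E_2$-term of its spectral sequence is integral link homology (see also \cite{Kr}), so the prime $2$ is no longer excluded. However, nearly all of this $E_2$-term is cancelled by differentials: the cohomology of the underlying spectrum records only the number of components of the link. Other cohomology theories give link homologies there only under additional hypotheses.

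\medskip
\noindent
Here we attach to an oriented link $L$ and a normalized Hochschild degree $a$ a spectrum $X^a(L)$. We also construct a lift $\cX^a(L)$ to the category of synthetic spectra \cite{P}, whose objects have bigraded cohomology. We prove the following (see theorems \ref{main} and \ref{knots}).
\begin{enumerate}
\item Both objects are invariants of $L$ up to equivalence. There is no framing, no undetermined shift and no inverted prime.
\item Over any commutative ring, the bigraded cohomology of $\cX^a(L)$ is the degree $a$ part of the triply graded homology of $L$. The resulting Steenrod operations extend those of \cite{Ki} to all primes.
\item The rational cohomology of $X^a(L)$ is the degree $a$ part of the link homology, with the two remaining gradings added. The same is true over $\Z$ when that part is torsion free.
\item For a knot, $X^a(L)$ is the smash product of $\C P^\infty_+$ with a finite spectrum, which is also an invariant. At each prime, every nonzero element of the reduced Steenrod algebra acts nontrivially on the cohomology of one of these finite spectra.
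\end{enumerate}
In the presence of torsion, statement (2) is unaffected, but in (3) we obtain over $\Z$ only a spectral sequence which collapses rationally. We do not prove that it collapses integrally in that case. Nor do we exhibit two links with the same homology and different spectra.

\medskip
\noindent
Geometric models for the rational theory are due to Webster and Williamson \cite{WW1,WW2}, Bezrukavnikov and Tolmachov \cite{BT}, and Trinh \cite{T}. They separate the Hochschild degrees by means of weights or Springer theory, and our use of weights follows them. Soergel bimodules over complex oriented ring spectra are studied by Liu \cite{Li}. Our spectra differ in kind from the Khovanov spectra of Lipshitz and Sarkar \cite{LS}: the reduced powers here raise the polynomial degree and preserve the homological degree.

\subsection{The basic argument}
The Hochschild homology of a Bott--Samelson bimodule is the equivariant cohomology of a manifold $G_{i_1}\times_T\cdots\times_T G_{i_\ell}$, which maps to $U(n)$ by multiplication \cite{WW1,Ki2}. The cancellation mentioned above takes place between different Hochschild degrees. So we need to separate these degrees at the level of spaces.

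\medskip
\noindent
We do this with the function $\re\tr$. On $U(n)$ it is the Morse--Bott function of Frankel \cite{F}, with critical values $2k-n$, and it underlies Miller's stable splitting \cite{M}. We pull it back to Bott--Samelson spaces and show that the layer around the value $2k-n$ carries exactly the $k$-th Hochschild homology. The trace is cyclic, which gives invariance under conjugation. It is linear in the matrix entries, which reduces the second Markov move to a computation on a disc.

\subsection{Organization of the Paper}
Section \ref{enrich} defines the layers and establishes their geometric properties. Section \ref{hoch} identifies their cohomology with Hochschild homology, together with the Steenrod action. Section \ref{braid} introduces the synthetic lift and verifies the braid relations. Section \ref{link} treats the Markov move and proves the main theorems. The Appendix shows that the rational spectral sequence collapses.

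\subsection{Assumptions for the Paper}
Let $G=U(n)$, with diagonal torus $T$. Let $G_i\supset T$ be the block diagonal subgroup with roots $\pm\alpha_i$, where $\alpha_i=x_i-x_{i+1}$, and put $G_i^\circ=G_i\setminus T$. Let $R=H^*(BT)=\Z[x_1,\dots,x_n]$, and let $S\subset R$ be the symmetric polynomials. An $R$-module is torsion free over $R$ if and only if it is torsion free over $S$. Cohomology is integral unless coefficients are shown. Diagrams, fibers and cofibers are understood in the $\infty$-categorical sense. The reduced Steenrod algebra is the quotient of the mod $p$ Steenrod algebra by the ideal generated by the Bockstein.

\section{Topological enrichment of the Hochschild degree}\label{enrich}

\noindent
All equivalences in this section are equivalences of spectra, with no localization.

\begin{defn}
A \emph{block} is a manifold $A$ with commuting free left and right actions of $T$, an equivariant map $\mu:A\to G$, and a $T\times T$-equivariant virtual vector bundle called its twist. The twist is zero unless specified. The product of two blocks is $AA'=A\times_TA'$, where the maps $\mu$ are multiplied and the twists are added. The unit is $T$. Let $T$ act on $A$ by conjugation, and set
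\[ f=\re\tr\circ\,\mu,\qquad A[k]=\{f<2k-n+1\}\subset A. \]
We define $\Phi_k(A)$ to be the cofiber of the map of Thom spectra of the twist induced by $A[k-1]_{hT}\to A[k]_{hT}$.
\end{defn}

\noindent
The homotopy orbits of $AA'$ and of $A'A$ are both those of $A\times A'$ under the action $(t,t')(g,g')=(tgt'^{-1},t'g't^{-1})$. Since the trace is cyclic, we get a natural equivalence
\begin{equation}\label{rot}
\Phi_k(AA')\simeq\Phi_k(A'A).
\end{equation}
It is $S$-linear in cohomology, because the $G$-bundles induced from the two copies of $T$ are isomorphic. We use it freely to move a factor to the end of a product.

\medskip
\noindent
Write $Q_i$ for the formal cofiber of $G_i^\circ\to G_i$. Thus $\Phi_k(AQ_i)$ is the cofiber of $\Phi_k(AG_i^\circ)\to\Phi_k(AG_i)$, and several letters $Q_i$ call for iterated cofibers. A superscript $-\alpha$ on a letter with index $i$ means that we subtract from its twist the trivial complex line bundle on which the left copy of $T$ acts through $\alpha_i$.

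\begin{claim}\label{purity}
There is an equivalence $\Phi_k(AQ_i^{-\alpha})\simeq\Phi_k(A)$, natural in the block $A$.
\end{claim}
\begin{proof}
The off-diagonal part of the Lie algebra of $G_i$ is the representation $\alpha_i$. Let $\mathbb D$ be a small open disc in it. Make $\mathbb D\times T\times\R$ a block by $\mu(y,t,s)=\exp(sy)t$. For this block and for its slices $s=0$ and $s=1$, multiply by $A$ and take the cofiber of the inclusion of $\{y\neq0\}$. On every open sublevel set, this cofiber is the Thom spectrum of the normal bundle of $\{y=0\}$. On $\{y=0\}$ the function $f$ does not depend on $s$, so both slices include by equivalences. The slice $s=1$ gives $\Phi_k(AQ_i)$ by excision. On the slice $s=0$ the function $f$ does not involve $y$, and we get $\Phi_k(A)$ twisted by $\alpha_i$.
\end{proof}

\noindent
For a sequence $w=(i_1,\dots,i_\ell)$, put $G_w=G_{i_1}\cdots G_{i_\ell}$. The $R$-bimodule $H^*_T(G_w/T)$ is the Bott--Samelson bimodule
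\[ B_w=B_{i_1}\otimes_R\cdots\otimes_RB_{i_\ell},\qquad B_i=R\otimes_{R^{s_i}}R \]
(see \cite{Ki2}). We write $x_j$ and $x_j'$ for the left and right actions. The Hochschild homology $\HH_*(B)$ is the homology of $B\otimes\Lambda(\theta_1,\dots,\theta_n)$, with $d\theta_j=x_j-x_j'$. We give $\theta_j$ Hochschild degree $1$ and topological degree $1$, and $x_j$ topological degree $2$.

\begin{claim}\label{local}
Let $A$ be a block, let $j=i\pm1$, and let $G_{ij}$ be the subgroup generated by $G_i$ and $G_j$.
\begin{enumerate}[(a)]
\item Multiplication maps $\Phi_k(AG_iG_i^\circ)$ and $\Phi_k(AG_i^\circ G_i)$ to $\Phi_k(AG_i)$ by equivalences.
\item The functor $\Phi_k(A\,-)$ takes the following square to a pushout:
\[ \xymatrix{ G_iG_i\ar[r]\ar[d] & G_iG_jG_i\ar[d]\\ G_i\ar[r] & G_{ij}.} \]
\item Let $H(A')$ denote either $H^*(\Phi_k(G_wA'))$ or $\HH_*(B_w\otimes_RH_T^*(A'/T))$. There are isomorphisms of graded $S$-modules
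\begin{gather*}
H(G_iG_i)\cong H(G_i)\oplus H(G_i)[-2],\\
H(G_iG_jG_i)\oplus H(G_i)\cong H(G_{ij})\oplus H(G_iG_i).
\end{gather*}
\end{enumerate}
\end{claim}
\begin{proof}
The maps in (a) come from fiber bundles with fiber $\C$, along which $f$ is constant.

The square in (b) is that of \cite[Lemma 5.7]{Ki1}. Its right vertical map is proper, and is a homeomorphism away from the closed submanifold $G_iG_i$, which is the preimage of $G_i$. These properties persist after multiplying by $A$ and restricting to open sublevel sets. They make the square a homotopy pushout.

The first isomorphism in (c) is the Leray--Hirsch theorem for the $\C P^1$-bundle $G_iG_i\to G_i$. For the second, the right vertical map in (b) is a proper map of degree one between oriented manifolds. Its Gysin map is left inverse to pullback, equivariantly and over any pair of open sets. So the Mayer--Vietoris sequence is split short exact. Both arguments also apply to the $T\times T$-equivariant cohomology of the blocks themselves. There they give isomorphisms of bimodules, to which we apply $\HH_*(B_w\otimes_R-)$.
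\end{proof}

\noindent
We now prepare for adding a strand. Let $D\subset\C$ be the open unit disc.

\begin{claim}\label{disc}
Let $r:P\to\R$ and $\varphi:P\to\C$ be continuous functions on a manifold, and let $c\in\R$. For $Z\subset\C$, put
\[ P_Z=\{(p,z)\in P\times Z:\ r(p)+\re(z\varphi(p))<c\}. \]
Put $U=\{r+|\varphi|<c\}$ and $W=\{r-|\varphi|<c\}$. Then the projections $P_D\to W$ and $P_{\bar D}\to W$ are equivalences, and the following square is a homotopy pushout:
\[ \xymatrix{U\times S^1\ar[r]\ar[d] & P_{S^1}\ar[d]\\ U\ar[r] & W.} \]
\end{claim}
\begin{proof}
The sets $P_D$ and $P_{\bar D}$ are open in the respective products and have nonempty convex fibers over $W$. This gives the first assertion. Let $W'=W\cap\{\varphi\ne0\}$, and let $O\subset P_{S^1}$ be the open set where $z\varphi\neq|\varphi|$. The fibers of $O\to W'$ are open arcs, which contract to the point $z=-\bar\varphi/|\varphi|$. Hence $O\to W'$ and $O\cap(U\times S^1)\to U\cap W'$ are equivalences. Now compare the open covers $P_{S^1}=(U\times S^1)\cup O$ and $W=U\cup W'$.
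\end{proof}

\noindent
A block $P$ for $U(n)$ gives a block $P^+=P\times U(1)$ for $U(n+1)$, whose diagonal torus we call $T^+$.

\begin{thm}\label{markov}
There are equivalences, natural in $P$:
\begin{enumerate}[(a)]
\item $\Phi_k(P^+)\simeq(\Phi_k(P)\vee\Sigma\Phi_{k-1}(P))\wedge\C P^\infty_+$;
\item $\Phi_k(P^+G_n^\circ)\simeq\Phi_k(P)$ and $\Phi_k(P^+(G_n^\circ)^{-\alpha})\simeq\Sigma^{-2}\Phi_k(P)$;
\item $\operatorname{cofiber}\big(\Phi_k(P^+)\to\Phi_k(P^+G_n)\big)\simeq\Sigma^2\Phi_{k-1}(P)$.
\end{enumerate}
\end{thm}
\begin{proof}
On $n+1$ strands, the $k$-th sublevel set is cut at $c=2k-n$. For (a), apply claim \ref{disc} with $r=f$ and $\varphi=1$. Then $U=P[k-1]$ and $W=P[k]$. The section $z=-1$ stably splits the pushout as $W_+\vee\Sigma U_+$, and the last circle of $T^+$ acts trivially.

\smallskip
\noindent
For the other parts, identify $P^+G_n$ with $P\times SU(2)$, and write elements of $SU(2)$ as $\left(\begin{smallmatrix}z&-\bar b\\ b&\bar z\end{smallmatrix}\right)$. An element $(t,t_{n+1})\in T^+$ conjugates $P$ by $t$, fixes $z$, and multiplies $b$ by $t_{n+1}/t_n$. The subspace $P^+$ is $\{b=0\}$. If $h=\mu(p)$, then the real part of the trace on $P\times SU(2)$ is
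\[ r+\re\big(z(1+h_{nn})\big),\qquad r=\sum_{j<n}\re h_{jj}. \]
We use claim \ref{disc} with this $r$ and with $\varphi=1+h_{nn}$. Put $f_\pm=r\pm|1+h_{nn}|$.

\smallskip
\noindent
The set $\{b\neq0\}$ is $P\times D\times U(1)$. It is induced from the space $P\times D$ with its action of the subtorus $\{t_{n+1}=t_n\}\cong T$, on which $\alpha_n$ is trivial. So the homotopy orbits of its sublevel set are $\{f_-<c\}_{hT}$, and the twist $-\alpha$ contributes $\Sigma^{-2}$.

\smallskip
\noindent
Next, $SU(2)$ is obtained from $\bar D\times U(1)$ by collapsing the circles over $S^1=\partial\bar D$. By excision and the same induction of groups, the cofiber on sublevel sets in (c) is that of $(P_{S^1})_{hT}\to(P_{\bar D})_{hT}$. By claim \ref{disc}, this is the cofiber of $(U\times S^1)_{hT}\to U_{hT}$. That cofiber is $\Sigma^2(U_{hT})_+$, where $U=\{f_+<c\}$.

\smallskip
\noindent
It remains to find natural conjugation-equivariant homeomorphisms $\psi_\pm$ of $P$ with $f_\pm\circ\psi_\pm=f\pm1$. For $0\le\rho\le1$, the map $x\mapsto x-\frac\rho2(1-x^2)$ is an increasing homeomorphism of $[-1,1]$. For $\zeta=\rho e^{i\vartheta}$ with $|\vartheta|\le\pi$, let $\vartheta'\in[-\pi,\pi]$ have the sign of $\vartheta$ and satisfy
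\[ \cos\vartheta'=\cos\vartheta-\tfrac\rho2\sin^2\vartheta. \]
Put $\lambda_+(\zeta)=e^{i(\vartheta'-\vartheta)}$. This function is continuous on $\bar D$, with $\lambda_+(0)=1$. The map $\zeta\mapsto\lambda_+(\zeta)\zeta$ is a homeomorphism of $\bar D$, and
\[ |1+\lambda_+(\zeta)\zeta|^2=1+2\rho\cos\vartheta'+\rho^2=(1+\re\zeta)^2. \]
Put $\lambda_-(\zeta)=-\lambda_+(-\zeta)$, and define
\[ \psi_\pm(p)=p\cdot\operatorname{diag}(1,\dots,1,\lambda_\pm(h_{nn})). \]
These are homeomorphisms. They commute with conjugation and with maps of blocks, and they lift to the twist. They change no diagonal entry of $h$ other than $h_{nn}$, so $f_\pm\circ\psi_\pm=f\pm1$. Thus $\psi_+$ identifies $P[k-1]$ with $\{f_+<c\}$, and $\psi_-$ identifies $P[k]$ with $\{f_-<c\}$. All of this is compatible with varying $k$, which proves (b) and (c).
\end{proof}

\begin{defn}\label{cube}
Let $\beta$ be a braid word on $n$ strands, with $\ell$ letters and exponent sum $e$. Assign to its letters the arrows
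\[ \sigma_i:\ T\longrightarrow G_i,\qquad\qquad \sigma_i^{-1}:\ G_i^{-\alpha}\longrightarrow Q_i^{-\alpha}. \]
Their product gives a cube of spectra $v\mapsto\Phi_k(\beta_v)$, for $v\in\{0,1\}^\ell$. For a cube of this shape, $\Tot$ denotes the object obtained by taking cofibers in the directions of the positive letters and fibers in the directions of the negative letters. These cubes are the layers of the cube of broken symmetries of \cite{Ki1}.

\smallskip
\noindent
In equivariant cohomology, the quotients of the two arrows by the right action of $T$ give the elementary Rouquier complexes $B_i\to R$ and $R\to B_i[2]$. The first map is multiplication. The second is the Gysin map, which is $1\mapsto x_i-x_{i+1}'$ up to sign. In both complexes $B_i$ has cochain degree $0$. Let $F(\beta)$ be the tensor product of these complexes, with terms $B_v$. For a commutative ring $\F$ and $a=2k-n-e$, define the triply graded homology $\cH^{a,s,d}(\beta;\F)$ to be the part of topological degree $d-k+2e$ in
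\[ H^{s+k}\big(\HH_k(F(\beta)\otimes\F)\big). \]
\end{defn}

\section{The cohomology of the layers and the action of the Steenrod algebra}\label{hoch}

\noindent
We work over $\Z$ in this section. Let $N(w)$ be the number of subsequences of $w$ whose product in the symmetric group is trivial. Over the fraction field of $R$, the bimodule $B_w$ is a sum of permutation-twisted copies of that field, one for each subsequence. Only the untwisted copies have Hochschild homology. So $\HH_k(B_w)$ has rank $\binom nkN(w)$ over $R$.

\medskip
\noindent
The induction in the next proof is the usual one for Markov traces, used in \cite{Ra} to show that Hochschild homology is free. Statement (ii) is known; we include it for completeness.

\begin{thm}\label{even}
For every sequence $w$ and every $k$:
\begin{enumerate}[(i)]
\item $H^*(\Phi_k(G_w))$ is torsion free over $S$, and is concentrated in degrees congruent to $k$ modulo $2$;
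\item $\HH_k(B_w)$ is projective over $S$.
\end{enumerate}
The same holds if one letter of $G_w$ is replaced by a group $G_{ij}$.
\end{thm}
\begin{proof}
Call $w$ good if (i) and (ii) hold for all $k$. Goodness is invariant under rotation, by (\ref{rot}) and the trace property of Hochschild homology. We induct on the number of strands and then on the length. The case of one strand is clear.

\smallskip
\noindent
Let $w$ be a sequence on $n+1$ strands, and assume that all shorter ones are good. By claim \ref{local}(c), $w$ is good if it contains $(i,i)$. By the same claim, goodness passes from a sequence containing $(i,j,i)$ to the product with $G_{ij}$ in its place, and from there to the sequence containing $(j,i,j)$. Distant letters commute. Now braid moves transform any sequence either into one containing some $(i,i)$, or into a reduced one in which $n$ occurs at most once. So we may assume that our block is $P^+$ or $P^+G_n$, where $P=G_u$ is good on $n$ strands.

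\smallskip
\noindent
The block $P^+$ is good by theorem \ref{markov}(a) and the K\"unneth formula. For $P^+G_n$, theorem \ref{markov}(b) gives a cofiber sequence
\[ \Phi_k(P)\longrightarrow\Phi_k(P^+G_n)\longrightarrow\Phi_k(P^+Q_n). \]
By claim \ref{purity} and the Thom isomorphism, both outer terms have cohomology of parity $k$. So the middle term does too. The cofiber in theorem \ref{markov}(c) has the opposite parity. Hence $H^*(\Phi_k(P^+G_n))$ injects into the torsion free module $H^*(\Phi_k(P^+))$. This proves (i).

\smallskip
\noindent
For (ii), multiplication by $x_{n+1}-x'_{n+1}$ on $B_n$ has kernel generated by $x_n-x'_{n+1}$. Up to shift, both its kernel and its cokernel are the regular bimodule. Writing $x=x_{n+1}$, we obtain a long exact sequence
\[ \cdots\to\HH_{k-1}(B_u)[x]\to\HH_k(B_w)\to\HH_k(B_u)[x]\to\HH_{k-2}(B_u)[x]\to\cdots \]
in which the terms involving $B_u$ are computed on $n$ strands. Since $N(w)=N(u)$, the rank of $\HH_k(B_w)$ is the sum of the ranks of its two neighbors. So the connecting maps have rank zero. Their targets are torsion free, so they vanish. Thus $\HH_k(B_w)$ is an extension of projective modules.

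\smallskip
\noindent
The last assertion of the theorem follows from claim \ref{local}(c).
\end{proof}

\noindent
In particular, $\HH_k(B_v)$ is a free abelian group, and its formation commutes with change of coefficients.

\begin{thm}\label{ident}
There is an isomorphism of cubes of graded $R$-modules
\[ H^*(\Phi_k(\beta_v))\cong\HH_k(B_v). \]
\end{thm}
\begin{proof}
First let $M=G_w$ and $H=H^*_T(M)$. The stabilizer of a point of $M$ is a subtorus defined by equalities $t_i=t_j$ among the coordinates. By the localization theorem, the restriction $\varrho:H\to H_T^*(M^T)$ becomes an isomorphism on inverting $\delta=\prod_{i<j}(x_i-x_j)$. The same holds for every $M[k]$. The fixed set consists of $N(w)$ components, each identified with $T$ by $\mu$. Therefore
\[ H_T^*(M^T)=\bigoplus_kL_k,\qquad L_k=\big(R\otimes H^k(T)\big)^{N(w)}. \]

\smallskip
\noindent
\emph{The Hochschild filtration.} The principal $T$-bundle $M_{hT}\to(M/T)_{hT}$ has Chern classes $x_j-x_j'$, up to sign. So its Serre spectral sequence has $E_3=\HH_*(B_w)$. This term is torsion free and has the same rank as $H$, so the sequence collapses there. Hence $H$ is projective over $S$, and $\varrho$ is injective. The map induced by $\varrho$ from $\HH_k(B_w)$ to $L_k$ is a generic isomorphism, so it is injective as well. It follows that the Serre filtration of $H$ is $\varrho^{-1}(L_{\le k})$, with quotients $\HH_k(B_w)$.

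\smallskip
\noindent
\emph{The trace filtration.} On $T$, the function $f=\sum\cos\vartheta_j$ is a perfect Morse function. Its critical points of index $k$ have value $2k-n$. So the spectral sequence of the filtration $M^T[k]$ collapses, with $k$-th column $L_k$. The spectral sequence of the filtration $M[k]$ agrees with it after inverting $\delta$, and its $E_1$-term is torsion free by theorem \ref{even}. So it also collapses, and $H^*(\Phi_k(M))$ injects into $L_k$. It follows that the trace filtration of $H$ is $\varrho^{-1}(L_{\ge k})$, with quotients $H^*(\Phi_k(M))$.

\smallskip
\noindent
\emph{The two filtrations are opposite.} We claim that
\begin{equation}\label{split}
H=\bigoplus_k\varrho^{-1}(L_k).
\end{equation}
Let $\bB\subset\bP_i$ be the Borel and minimal parabolic subgroups of $GL_n(\C)$. The inclusion of $M$ in the variety $\bP_{i_1}\times_\bB\cdots\times_\bB\bP_{i_\ell}$ is an equivariant homotopy equivalence. The fixed locus of that variety consists of $N(w)$ copies of $(\C^\times)^n$. So $\varrho\otimes\Q$ is a morphism of mixed Hodge structures. In degree $d$, the summand $L_k$ has type $(\frac{d+k}2,\frac{d+k}2)$. Morphisms respect Deligne's bigrading \cite{D}, so (\ref{split}) holds over $\C$, and hence over $\Q$.

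For a prime $p$, the module $H/p$ is projective over $S/p$, and $\delta$ is nonzero modulo $p$. Thus $\varrho$ stays injective modulo $p$, and its cokernel has no $\Z$-torsion. This gives (\ref{split}) over $\Z$. Consequently $\HH_k(B_w)$ and $H^*(\Phi_k(M))$ are both identified with $\varrho^{-1}(L_k)$.

\smallskip
\noindent
\emph{Naturality.} A general vertex $\beta_v$ is represented by a twisted pair $(M,M')$. Here $M'$ is the open set on which some letter $Q_i$ lies in $G_i^\circ$. The edges of the cube are inclusions of pairs, so they respect both filtrations and commute with $\varrho$. The Thom isomorphism identifies the cohomology of the pair with that of the closed submanifold $M\setminus M'$, which has the form $G_w$. It respects both filtrations, and on each fixed component it multiplies $\varrho$ by a product of roots. So the three steps above hold at every vertex, compatibly with the edges.
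\end{proof}

\begin{remark}\label{compare}
The proof embeds $\HH_k(B_v)\otimes\F_p$ in the mod $p$ cohomology of the fixed set, and this determines the Steenrod action on it. There the total reduced power sends $x_j$ to $x_j+x_j^p$ and fixes $\theta_j$. It multiplies the Thom class of a line bundle $-\alpha$ by $(1+\alpha^{p-1})^{-1}$. The formulas that define the action in \cite{Ki} restrict to these, because $x_j=x_j'$ on the fixed set and $\alpha_i^2=\alpha_i'^2$ in $B_i$.

\smallskip
\noindent
The paper \cite{Ki} uses the torus of $PU(n)$. If $p$ is odd and prime to $n$, one can split off the variable $x_1+\dots+x_n$. Our Steenrod module is then the one in \cite{Ki}, tensored with the homology $\F_p[x]\otimes\Lambda(\theta)$ of the unknot. If $p$ divides $n$, one has to use $U(n)$, as is done in \cite{Ki2}. For example, take the unknot $\sigma_1\sigma_2$ and $p=3$. The adjoint version has a spectral sequence converging to the Koszul homology of $1-s_1s_2$, which is singular on the root lattice modulo $3$. So it is infinite dimensional, and differs from the value $\F_3$ on one strand.
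\end{remark}

\section{Independence of presentation: the synthetic lift and the braid relations}\label{braid}

\noindent
We use the stable $\infty$-category $\mathrm{Syn}$ of $MU$-based synthetic spectra. We need the following results of Pstr\k{a}gowski \cite[Section 4]{P}.
\begin{enumerate}[(S1)]
\item There are an additive functor $\nu:\mathrm{Sp}\to\mathrm{Syn}$ and an exact functor $\tau^{-1}:\mathrm{Syn}\to\mathrm{Sp}$, with $\tau^{-1}\nu\simeq\mathrm{id}$.
\item The functor $\nu$ preserves cofiber sequences that are short exact in $MU$-homology.
\item There is an object $C\tau$, and a natural isomorphism
\[ [\nu Y,\Sigma^s(C\tau\otimes\nu Y')]\cong\Ext^{s,0}_{MU_*MU}(MU_*Y,MU_*Y'). \]
\end{enumerate}
Define the bigraded cohomology of a synthetic spectrum by
\[ \bH^{s,d}(\cX;\F)=[\cX,\Sigma^s(C\tau\otimes\nu\Sigma^dH\F)]. \]
Every stable cohomology operation acts naturally on it, in the degree $d$.

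\medskip
\noindent
Call a spectrum \emph{even} if it is bounded below and its integral homology is free and concentrated in even degrees. Its $MU$-homology is then free and even. By (S2), $\nu$ preserves cofiber sequences and pushout squares of even spectra. The sublevel sets we use are semialgebraic, so their homology has finite type. By theorem \ref{even}, claim \ref{purity} and the Thom isomorphism, each $\Sigma^k\Phi_k(\beta_v)$ is even.

\begin{defn}
For a braid word $\beta$ with exponent sum $e$, set
\begin{align*}
\cX_k(\beta)&=\Sigma^{-k}\Tot\,\nu\big(\Sigma^{k-2e}\Phi_k(\beta_\bullet)\big),\\
X_k(\beta)&=\tau^{-1}\cX_k(\beta)\simeq\Sigma^{-2e}\Tot\,\Phi_k(\beta_\bullet).
\end{align*}
\end{defn}

\begin{claim}\label{cohom}
For $a=2k-n-e$, we have $\bH^{s,d}(\cX_k(\beta);\F)\cong\cH^{a,s,d}(\beta;\F)$. The Steenrod operations on the left are induced by those on the vertices of the cube.
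\end{claim}
\begin{proof}
Since $H\F$ is an $MU$-module, the comodule $MU_*H\F$ is extended from the $MU_*$-module $\F$. For even $Y$, (S3) therefore gives
\[ \bH^{s,d}(\nu Y;\F)=\Ext^{s,0}_{MU_*}(MU_*Y,\Sigma^d\F). \]
This is $H^d(Y;\F)$ for $s=0$, and is zero otherwise. So the spectral sequence of the cube is concentrated in one row. By theorem \ref{ident}, that row is the complex $\HH_k(F(\beta)\otimes\F)$, with the stated shifts.
\end{proof}

\begin{thm}\label{braidinv}
Up to equivalence, $\cX_k(\beta)$ depends only on the conjugacy class of the braid represented by $\beta$.
\end{thm}
\begin{proof}
Invariance under rotation of the word follows from (\ref{rot}). So we may assume that a relation is applied at the end of the word. Let $A$ be a vertex of the cube formed by the remaining letters, and write $\langle A'\rangle=\nu(\Sigma^{k-2e}\Phi_k(AA'))$. All the equivalences below are natural in $A$, so they pass to $\Tot$.

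\smallskip
\noindent
\emph{Distant letters.} For $|i-j|>1$, the blocks $G_iG_j$ and $G_jG_i$ are the same subgroup of $G$. This identifies the two squares.

\smallskip
\noindent
\emph{The relation $\sigma_i\sigma_j\sigma_i=\sigma_j\sigma_i\sigma_j$.} For $J\subset\{1,2,3\}$, let $M_J$ be the corresponding subproduct of $G_iG_jG_i$, and let $E_J$ be its image in $G$. The map $M_J\to E_J$ is an isomorphism unless $J=\{1,3\}$ or $\{1,2,3\}$. At these two vertices we have the square of claim \ref{local}(b). It gives a pushout of even spectra, which $\nu$ preserves. Hence the cubes $\langle M_J\rangle$ and $\langle E_J\rangle$ have the same total cofiber.

The map $J\mapsto E_J$ goes from the poset of proper subsets to the poset
\[ \mathcal E=\{T,\,G_i,\,G_j,\,G_iG_j,\,G_jG_i\}. \]
It is cofinal. Indeed, for $E=G_i$ the poset $\{J:E_J\supset E\}$ is the zigzag $12\supset1\subset13\supset3\subset23$, and for every other $E$ it has a least element. So the total cofiber is the cofiber of $\operatorname{colim}_{\mathcal E}\langle E\rangle\to\langle G_{ij}\rangle$. This expression is symmetric in $i$ and $j$.

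\smallskip
\noindent
\emph{The relation $\sigma_i\sigma_i^{-1}=1$.} The sum $\alpha_i\oplus\R$ is the restriction of the representation $\mathfrak{su}(2)$ of $G_i$. The adjoint action therefore moves the twist $-\alpha$ to the left of the first letter, compatibly with $T\subset G_i$. We absorb it into $A$. The square to be totalized is then
\[ \xymatrix{\langle G_i\rangle\ar[r]\ar[d]&\langle G_iG_i\rangle\ar[d]\\ \langle Q_i\rangle\ar[r]&\langle G_iQ_i\rangle,} \]
with fibers taken vertically and cofibers horizontally. By claim \ref{local}(a), the sequence $G_iG_i^\circ\to G_iG_i\to G_iQ_i$ gives a cofiber sequence of even spectra. So the right vertical fiber is $\langle G_iG_i^\circ\rangle$, and multiplication identifies it with $\langle G_i\rangle$. Multiplication is also a retraction of the top arrow. Thus the map between the vertical fibers is the inclusion of the fiber of $\langle G_i\rangle\to\langle Q_i\rangle$. Its cofiber is $\langle Q_i\rangle$. With the twist restored, this is $\langle T\rangle$ by claim \ref{purity}.

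\smallskip
\noindent
\emph{The relation $\sigma_i^{-1}\sigma_i=1$.} The twist is already on the left, and the same argument applies with $G_i^\circ G_i$ in place of $G_iG_i^\circ$.
\end{proof}

\section{Independence of presentation: the Markov move and the homotopy type of a link}\label{link}

\noindent
Let $L$ be the closure of a braid word $\beta$ on $n$ strands with exponent sum $e$.

\begin{defn}
For $a=2k-n-e$, put $\cX^a(L)=\cX_k(\beta)$ and $X^a(L)=X_k(\beta)$. For $a$ of the other parity, both are zero. The center of $G$ acts trivially on all our spaces and twists. Let $\bar T$ be the quotient of $T$ by the center, and define $\bar X^a(L)$ by using $\bar T$ in place of $T$ in all homotopy orbits.
\end{defn}

\begin{thm}\label{main}
Let $L$ be an oriented link, $a$ an integer and $\F$ a commutative ring.
\begin{enumerate}
\item The objects $\cX^a(L)$, $X^a(L)$ and $\bar X^a(L)$ depend only on $L$, up to equivalence.
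\item There is an isomorphism
\[ \bH^{s,d}(\cX^a(L);\F)\cong\cH^{a,s,d}(L;\F). \]
In particular, for every prime $p$, the triply graded group $\cH(L;\F_p)$ is a link invariant as a module over the reduced Steenrod algebra.
\item There is a spectral sequence
\[ E_2^{s,d}=\cH^{a,s,d}(L;\F)\ \Longrightarrow\ H^{s+d}(X^a(L);\F), \]
compatible with Steenrod operations. It collapses for $\F=\Q$. It collapses for $\F=\F_p$ if $\cH^a(L;\Z)$ has no $p$-torsion. If $\cH^a(L;\Z)$ is torsion free, then
\[ H^m(X^a(L);\Z)\cong\bigoplus_{s+d=m}\cH^{a,s,d}(L;\Z). \]
\item We have $X^a(L)\simeq\bar X^a(L)\wedge\C P^\infty_+$. If $L$ is a knot, then $\bar X^a(L)$ is a finite spectrum.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By Markov's theorem and theorem \ref{braidinv}, it suffices to show that
\[ \cX_k(\beta\sigma_n)\simeq\cX_{k-1}(\beta),\qquad \cX_k(\beta\sigma_n^{-1})\simeq\cX_k(\beta), \]
since both equivalences preserve $a$. Let $P=\beta_v$. Theorem \ref{markov}(c) gives a cofiber sequence of even spectra, natural in $v$:
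\[ \Sigma^{k-1-2e}\Phi_{k-1}(P)\to\Sigma^{k-2e-2}\Phi_k(P^+)\to\Sigma^{k-2e-2}\Phi_k(P^+G_n). \]
Applying $\nu$ and totalizing gives the first equivalence. Theorem \ref{markov}(b) gives a cofiber sequence of even spectra
\[ \Sigma^{k-2e}\Phi_k(P)\to\Sigma^{k-2e+2}\Phi_k(P^+G_n^{-\alpha})\to\Sigma^{k-2e+2}\Phi_k(P^+Q_n^{-\alpha}), \]
which gives the second. Applying $\tau^{-1}$ proves the assertion for $X^a(L)$.

The center is a direct factor of $T$, so each layer is its $\bar T$-version smashed with $\C P^\infty_+$. In particular the $\bar T$-versions have the same evenness properties. The equivalences we have used are all induced by equivariant maps of spaces and bundles on which the center acts trivially. So the proof applies equally to $\bar X^a(L)$.

\smallskip
\noindent
(2) This is claim \ref{cohom}. The groups vanish for odd $d$, so the Bockstein acts by zero. The action is compared with that of \cite{Ki} in remark \ref{compare}.

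\smallskip
\noindent
(3) The spectral sequence is that of the cube $\Phi_k(\beta_\bullet)$, and theorem \ref{ident} identifies its $E_2$-term. It collapses rationally by theorem \ref{collapse} in the Appendix. If $\cH^a(L;\Z)$ has no $p$-torsion, the $p$-local $E_2$-term embeds in the rational one, so the $p$-local sequence collapses. The mod $p$ $E_2$-term is then the reduction of the $p$-local one, so it consists of permanent cycles. In the torsion free case the integral sequence collapses, and there is no extension problem.

\smallskip
\noindent
(4) The splitting was noted above. On each elementary Rouquier complex, the left action of $x_j$ is homotopic to the right action of $x_{s_i(j)}$. The homotopy is given, up to sign, by the multiplication or Gysin map going in the opposite direction. For a knot, all the $x_j$ therefore act equally on $\cH(L;\Z)$, which is consequently finitely generated over $\Z[x_1]$. By the spectral sequence, so is
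\[ H^*(X^a(L))=H^*(\bar X^a(L))[x_1]. \]
Hence $\bar X^a(L)$ has finitely generated total cohomology. It is bounded below and of finite type, so it is finite.
\end{proof}

\noindent
For the unknot, $\bar X^{-1}=S^0$ and $\bar X^1=S^1$, and the other $\bar X^a$ vanish. We now show that the spectra of knots are in general far from being wedges of Moore spectra. The proof adapts the classical approximation of loop spaces by broken paths.

\begin{thm}\label{knots}
Let $\phi:Z\to\Omega SU(n)$ be a map from a finite complex, with $n\ge2$. Then there are a knot $K$, an integer $a$ and a space $Y$ with $\bar X^a(K)\simeq\Sigma^\infty_+Y$, such that $\phi$ factors through $Y$ up to homotopy. Consequently, for every prime $p$, every nonzero element of the reduced Steenrod algebra acts nontrivially on some $H^*(\bar X^a(K);\F_p)$.
\end{thm}
\begin{proof}
For a sequence $w$, let $O_w$ be the product of the corresponding blocks $G_i^\circ$. Let $u$ be a reduced expression for the longest permutation. Then $\mu$ identifies $O_u$ with the open Bruhat stratum of $G$. Let $v$ be $u$ followed by its reverse. For a fixed $g$ in the open stratum, the factorization $x=(xg)g^{-1}$ gives a section $\eta$ of $O_v\to G$ over a contractible neighborhood $U$ of $1$.

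\smallskip
\noindent
Let $c=(1,\dots,n-1)$, and fix $o\in O_c$. Identify $\Omega SU(n)$ with a component of the space of paths in $G$ from $\mu(o)$ to $-1$. Then $\phi$ is a family of paths $\gamma_z$. Choose $N$ so that $\gamma_z(t)^{-1}\gamma_z(t')\in U$ whenever $|t-t'|\le1/N$. Let $\beta$ be the braid word with indices $cv^N$ and all exponents negative, and let $\ell$ be its length. Its permutation $\pi$ is an $n$-cycle, so its closure is a knot $K$. Put $O=O_{cv^N}$ and $Y=O[0]_{h\bar T}$.

\smallskip
\noindent
The space $O$ retracts equivariantly onto a copy of $T\pi$. The map $t\mapsto t\,\pi(t)^{-1}$ is an isomorphism from $\bar T$ onto the kernel of the determinant. So $\det:O_{h\bar T}\to S^1$ is an equivalence. The twist is minus a sum of $\ell$ complex line bundles on $O_{h\bar T}$, and is therefore trivial. Since $O[-1]$ is empty and $e=-\ell$, we find
\[ \bar X^{\ell-n}(K)\simeq\Sigma^\infty_+Y. \]

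\smallskip
\noindent
Elements of $G[0]$ do not have $1$ as an eigenvalue. Moving all eigenvalues towards $-1$ contracts $G[0]$ equivariantly. The space $Y$ maps to the homotopy pullback $Y'$ of
\[ O_{h\bar T}\longrightarrow G_{h\bar T}\longleftarrow G[0]_{h\bar T}. \]
This pullback fibers over $O_{h\bar T}\simeq S^1$ with fiber $\Omega G$. The fundamental group of the base permutes the components of the fiber simply transitively, because both are measured by the determinant. Thus each component of the fiber maps to $Y'$ by an equivalence, and $Y'\simeq\Omega SU(n)$.

\smallskip
\noindent
Map the contractible space $U^N$ to $O$ by sending $(g_1,\dots,g_N)$ to $[o,\eta(g_1),\dots,\eta(g_N)]$. The increments $\gamma_z(\frac{j-1}N)^{-1}\gamma_z(\frac jN)$ define a map $Z\to U^N$ whose image in $G$ is the point $-1$. This gives a map $Z\to Y$. The increments of the path $\gamma_z$ stopped at time $t$ give a null-homotopy of $Z\to U^N$, whose image in $G$ is $\gamma_z(t)$. So the composite $Z\to Y\to Y'$ is homotopic to $\phi$.

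\smallskip
\noindent
Finally, the reduced Steenrod algebra acts faithfully on the cohomology of $BU\simeq\Omega SU$. So a given nonzero operation is nonzero on some class of $\Omega SU(n)$, for large $n$. Take $Z$ to be a finite skeleton that detects its value.
\end{proof}

\section{Appendix}

\noindent
In this appendix all coefficients are rational. We compare the trace filtration with an algebraic filtration, and then apply a weight argument in the manner of \cite{WW2}.

\medskip
\noindent
Let $\bG=GL_n(\C)$. For a sequence $w$, consider the smooth variety
\[ V_w=\bG\times_\bB(\bP_{i_1}\times_\bB\cdots\times_\bB\bP_{i_\ell}) \]
and the proper map $\pi_w:V_w\to\bG$ given by $(g,p_1,\dots,p_\ell)\mapsto gp_1\cdots p_\ell g^{-1}$. We have $\pi_w^{-1}(G)=G\times_TG_w$. We use two published results.
\begin{enumerate}[(i)]
\item The complex $R\pi_{w*}\Q$ is a sum of shifts of direct summands of $R\pi_{\emptyset*}\Q$. Indeed, by the decomposition theorem it is a sum of shifted unipotent character sheaves. By Lusztig's classification, every unipotent character sheaf of $GL_n$ is a summand of the Grothendieck--Springer sheaf \cite{Lu}.
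\item Mixed Hodge modules are preserved, in the derived sense, by the six operations on complex varieties. Their cohomology groups carry natural mixed Hodge structures \cite{S}. Equivariant cohomology is handled by finite dimensional algebraic approximations to the Borel construction.
\end{enumerate}
Let $Z_k\subset\bG$ be the closed subvariety where $-1$ is a root of the characteristic polynomial of multiplicity at least $n-k$. On $Z_k\cap G$ we have $\re\tr\le2k-n$. So there are inclusions
\begin{equation}\label{zig}
G[k]\ \supset\ Z_k\cap G\ \subset\ Z_k.
\end{equation}

\begin{claim}\label{alg}
The preimages under $\pi_w$ of the inclusions \emph{(\ref{zig})} induce isomorphisms in $G$-equivariant rational cohomology.
\end{claim}
\begin{proof}
For the empty sequence, the three preimages are induced from the $T$-spaces $T[k]\supset Z_k\cap T\subset Z_k\cap\bB$. The middle space is the $k$-skeleton of $T$, for the product cell structure with base point $-1$. Both outer spaces deform onto it. By proper base change, the inclusions (\ref{zig}) thus induce isomorphisms in cohomology with coefficients in $R\pi_{\emptyset*}\Q$. The same is then true for its summands, and by (i) for $R\pi_{w*}\Q$. The equivariant statement follows from the Serre spectral sequence.
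\end{proof}

\begin{thm}\label{collapse}
The rational cohomology spectral sequence of the cube $\Phi_k(\beta_\bullet)$ collapses at $E_2$.
\end{thm}
\begin{proof}
Let $w$ be the sequence of indices of $\beta$. The smooth divisors $D_j=\{p_j\in\bB\}$ in $V_w$ have normal crossings. Let $\iota_j$ be the inclusion of the complement of $D_j$.

If the $j$-th letter is positive, let $C_j=\iota_{j!}\Q$, the fiber of $\Q\to\Q_{D_j}$. If it is negative, let $C_j=R\iota_{j*}\Q$, the cofiber of $\Q_{D_j}(-1)[-2]\to\Q$. Up to shift, each $C_j$ is a mixed Hodge module with a two-step filtration. Locally $C=\bigotimes_jC_j$ is an external product, so up to shift it is a filtered mixed Hodge module. Its graded pieces are sums of terms indexed by the vertices $v$. The term for $v$ is $\Q_{V_u}(-m)[-2m]$, placed in the cochain degree of $v$. Here $u$ is the subsequence of the letters equal to $G_i$ in $\beta_v$, and $m$ is the number of letters $Q_i$.

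\smallskip
\noindent
For a pair of $G$-invariant subsets $Z\supset Z'$ of $\bG$, the filtration gives a spectral sequence $E(Z,Z')$ converging to $H_G^*(Z,Z';R\pi_{w*}C)$. The submanifold $\pi_w^{-1}(G)$ is transverse to all intersections of the $D_j$. Hence $E(G[k],G[k-1])$ is the spectral sequence of the theorem, up to the Thom isomorphism for the twist. By claim \ref{alg}, the restriction maps
\[ E(G[k],G[k-1])\longrightarrow E(Z_k\cap G,Z_{k-1}\cap G)\longleftarrow E(Z_k,Z_{k-1}) \]
are isomorphisms on $E_1$. By (ii), the last one is a spectral sequence of mixed Hodge structures.

\smallskip
\noindent
Its $E_1^{s,d}$ is a sum of groups
\[ H_G^{d-2m}(\pi_u^{-1}Z_k,\pi_u^{-1}Z_{k-1})(-m)\cong H^{d-2m}(\Phi_k(G_u))(-m). \]
By the proof of theorem \ref{ident}, restriction to the fixed locus of the torus embeds such a group in a sum of copies of $\big(H^*(BT)\otimes H^k((\C^\times)^n)\big)(-m)$. This restriction is an algebraic map, and its target in the relevant degree is pure of weight $d+k$. So $E_1^{s,d}$ is pure of weight $d+k$. The differential $d_r$ lowers $d$ by $r-1$ and preserves weights. It therefore vanishes for $r\ge2$.
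\end{proof}

\end{document}
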